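\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{\bf Fully localized solitary gravity waves\\ and the non-collinearity condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study three-dimensional steady gravity waves without surface tension on the interface between two ideal fluids, each of which carries a uniform current at infinity. We prove that finite-energy waves localized in both horizontal directions can exist only if the two currents, measured in the frame of the wave, are non-collinear. In particular, the classical water wave problem has no such waves, in finite or infinite depth, whatever the sign of the elevation. Conversely, for non-collinear currents satisfying two explicit non-degeneracy conditions we construct real-analytic fully localized waves close to the lump of the KP-I equation. The role usually played by surface tension is taken over by non-collinearity, which makes the symbol of the interface elliptic.
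\end{abstract}

\section{Introduction}

We consider steady waves on the interface between two incompressible inviscid fluids under gravity. Points of space are written as $(x,z)$, $x=(x_1,x_2)$. In the frame moving with the wave velocity $c\in\R^2$ the fluids occupy the layers
\[
\Omega^-=\{-h_-<z<\eta(x)\},\qquad \Omega^+=\{\eta(x)<z<h_+\},
\]
separated by the free surface $\Sigma=\{z=\eta(x)\}$. They have constant densities $\rho_\pm$ and irrotational velocities
\[
u^\pm=(U^\pm,0)+\nabla\phi^\pm,\qquad U^\pm=V^\pm-c,
\]
where $V^\pm\in\R^2$ are the currents at infinity. The Euler equations reduce to
\begin{equation}\label{kin}
\Delta\phi^\pm=0\ \ \mbox{in }\Omega^\pm,\qquad
\partial_z\phi^\pm=0\ \ \mbox{at }z=\pm h_\pm,\qquad
u^\pm\cdot N=0\ \ \mbox{on }\Sigma,
\end{equation}
with $N=(-\nabla\eta,1)$. In the absence of surface tension the pressure is continuous:
\begin{equation}\label{dyn}
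\frac{\rho_-}{2}\bigl(|u^-|^2-|U^-|^2\bigr)-\frac{\rho_+}{2}\bigl(|u^+|^2-|U^+|^2\bigr)+G\eta=0\quad\mbox{on }\Sigma .
\end{equation}
Here $G=g(\rho_--\rho_+)$, and we treat $G$ as an independent parameter. For a layer of infinite depth the condition on the wall is omitted. If $\rho_+=0$, the upper layer is discarded and \eqref{kin}, \eqref{dyn} is the classical water wave problem.

\begin{definition}\label{def}
A \emph{fully localized wave} is a solution of \eqref{kin}, \eqref{dyn} such that
\[
\eta\in C^1(\R^2)\cap H^1(\R^2),\qquad \phi^\pm\in C^1(\overline{\Omega^\pm}),\qquad \nabla\phi^\pm\in L^2(\Omega^\pm),
\]
and $-h_-<\inf\eta\le\sup\eta<h_+$. It is \emph{trivial} if $\eta=0$ and $\nabla\phi^\pm=0$.
\end{definition}

Our subject is the question whether non-trivial fully localized waves exist without surface tension. We refer to the survey \cite{Survey} for its background.

For waves independent of $x_2$ surface tension is not needed, and the two-layer theory extends to large amplitudes \cite{AT}. In three dimensions the first fully localized waves were constructed by Groves and Sun \cite{GS} for strong surface tension. Further results were obtained in \cite{BGSW}, for weak surface tension in \cite{BGW1}, for infinite depth in \cite{BGW2}, and by perturbing the explicit KP-I lump in \cite{GLLWY}. Interfacial lumps were studied on the level of a model equation in \cite{KA}, again with surface tension. All existence theorems known to us use surface tension or a comparable higher-order term in the dynamic condition. Without it the steady problem is not elliptic, and even doubly periodic waves lead to small divisors \cite{IP}.

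In the negative direction, Craig \cite{Craig} excluded three-dimensional solitary gravity waves on a single layer of finite depth under the assumption $\eta\ge0$. This leaves open the case of waves that change sign, as lumps do. For deep water, integral and asymptotic constraints were found by Wheeler \cite{Wh}, and non-existence is known in two dimensions \cite{Hur,IT}.

The idea on which we rely comes from a different problem. For the free boundary problem of compressible elastodynamics, Trakhinin \cite{T18} showed that two non-collinear vector fields tangent to the boundary make the symbol of the free surface elliptic. The problem is then well-posed whether or not the Rayleigh--Taylor sign condition holds. The same condition had appeared for magnetic fields in \cite{T10}; see also \cite{SWZ}. A steady interface also carries two tangent fields, namely $u^+$ and $u^-$, and the corresponding \emph{non-collinearity condition} is
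\begin{equation}\label{NC}
U^+\times U^-:=U^+_1U^-_2-U^+_2U^-_1\neq0 .
\end{equation}

We show that \eqref{NC} is what decides the above question. If it fails, there are no non-trivial fully localized waves of any amplitude. If it holds, the linearized operator is elliptic of order one and is positive for $G$ below a threshold. At this threshold the long-wave limit is the KP-I equation, instead of the KP-II equation usually associated with gravity waves. Under two non-degeneracy conditions its lump gives rise to exact solutions of \eqref{kin}, \eqref{dyn}. To our knowledge, these are the first fully localized three-dimensional gravity waves with zero surface tension.

Two other ingredients are borrowed. Perturbing a non-degenerate long-wave soliton by means of a rescaled Fourier multiplier is a standard device \cite{FP}. It was combined with the theorem of Liu and Wei \cite{LW} on the KP-I lump in \cite{LWWY,GLLWY}. The non-existence proof uses virial identities, which are three-dimensional relatives of those of Starr \cite{Starr} and Longuet-Higgins \cite{LH}. We combine them in the way de Bouard and Saut \cite{dBS} did for the KP-II equation.

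The plan is the following. In Section \ref{s2} we flatten the layers and obtain a single equation for $\eta$, which is linearized in Section \ref{s3}. The main results are stated in Section \ref{s4}. Section \ref{s5} contains estimates for the linearized problem, Section \ref{s6} the proof of existence, and Section \ref{s7} the proof of non-existence. Section \ref{s8} lists some open problems.

\section{Reduced problem in a fixed domain}\label{s2}

In Sections \ref{s2}, \ref{s3}, \ref{s5} and \ref{s6} we assume that $\rho_\pm>0$ and $h_\pm<\infty$. The reflection $z\mapsto-z$ turns the upper layer into a lower one with elevation $-\eta$. So it is enough to treat a lower layer of depth $h$ with current $U$.

The map $(x,z)\mapsto(x,z+(1+z/h)\eta(x))$ takes the strip $\mathcal S=\R^2\times(-h,0)$ onto this layer. Let $v=(v',v_3)$ be the gradient of the transformed potential $\phi$ in the new variables, and put $\bar U=(U,0)$,
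\[
J=1+\frac\eta h,\qquad b=\Bigl(1+\frac zh\Bigr)\nabla\eta,\qquad
A=\begin{pmatrix}JI_2&-b\\-b^\top&(1+b\cdot b)/J\end{pmatrix}.
\]
The weak form of \eqref{kin} is
\begin{equation}\label{weak}
\int_{\mathcal S}A(\bar U+v)\cdot\nabla\chi=0\qquad\mbox{for all }\chi\in C^1_c(\overline{\mathcal S}),
\end{equation}
and the velocity on $\Sigma$ is
\begin{equation}\label{trace}
u=\bigl(U+v'-J^{-1}v_3\nabla\eta,\ J^{-1}v_3\bigr)\big|_{z=0}.
\end{equation}

We solve \eqref{weak} with the help of the projection onto gradients. Let $k\ne0$ be the Fourier variable dual to $x$, and let $\kappa=k/|k|$. Given $F=(F',F_3)\in C([-h,0];\mathbb C^3)$, define $\psi\in H^1(-h,0)$ by
\[
\int_{-h}^0\bigl(\partial_z\psi\,\partial_z\bar\chi+|k|^2\psi\bar\chi\bigr)dz
=\int_{-h}^0\bigl(F_3\,\partial_z\bar\chi-ik\cdot F'\,\bar\chi\bigr)dz
\quad\mbox{for all }\chi\in H^1(-h,0),
\]
and set $\mathcal P_kF=(ik\psi,\partial_z\psi)$.

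\begin{lemma}\label{lP}
The function $\mathcal P_kF$ is continuous in $z$, and $\sup_z|\mathcal P_kF|\le5\sup_z|F|$. If $F=(F',0)$ does not depend on $z$, then $\mathcal P_kF=((\kappa\cdot F')\kappa,0)$.
\end{lemma}

\begin{proof}
The Neumann Green function of $|k|^2-\partial_z^2$ is
\[
\mathfrak g(z,y)=\frac{\cosh\bigl(|k|(\min(z,y)+h)\bigr)\cosh\bigl(|k|\max(z,y)\bigr)}{|k|\sinh(|k|h)} .
\]
With derivatives taken off the diagonal, we have
\[
\psi=\int_{-h}^0\bigl(\partial_y\mathfrak g\,F_3-\mathfrak g\,ik\cdot F'\bigr)dy,\qquad
\partial_z\psi=F_3+\int_{-h}^0\bigl(\partial_z\partial_y\mathfrak g\,F_3-\partial_z\mathfrak g\,ik\cdot F'\bigr)dy .
\]
Since $|\sinh|\le\cosh$, the first derivatives of $\mathfrak g$ are bounded by $|k|\mathfrak g$ and the mixed derivative by $|k|^2\mathfrak g$. Moreover, $\int|k|^2\mathfrak g\,dy=1$. This gives the estimate. In the last case of the lemma, $\psi=-ik\cdot F'/|k|^2$.
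\end{proof}

Let $\mathcal P$ be the operator acting as $\mathcal P_k$ on Fourier transforms in $x$. For $F\in L^2(\mathcal S)$ the field $\mathcal PF$ is a gradient, and $F-\mathcal PF$ is orthogonal to gradients. Hence \eqref{weak} follows from
\begin{equation}\label{veq}
v=-\mathcal P\bigl[(A-I)(\bar U+v)\bigr].
\end{equation}
For small $\eta$ this equation is solved by a Neumann series in Section \ref{s6}. Put $\mathcal B_{h,U}(\eta)=\frac12(u\cdot u-|U|^2)$, with $u$ given by \eqref{trace}. Then \eqref{kin}, \eqref{dyn} reduces to
\begin{equation}\label{red}
\rho_-\mathcal B_{h_-,U^-}(\eta)-\rho_+\mathcal B_{h_+,U^+}(-\eta)+G\eta=0 .
\end{equation}

\section{Linearized problem}\label{s3}

\subsection{The symbol of the interface}

The field $(A-I)\bar U=(\eta U/h,-b\cdot U)$ is linear in $\eta$ and divergence-free. Its third component equals $-U\cdot\nabla\eta$ at $z=0$ and vanishes at $z=-h$. Therefore
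\begin{equation}\label{v0}
v^0:=-\mathcal P(\eta U/h,-b\cdot U)
\end{equation}
is the gradient of a harmonic function whose $z$-derivative is $U\cdot\nabla\eta$ at $z=0$ and zero at $z=-h$. It follows that
\begin{equation}\label{mh}
\bar U\cdot v^0|_{z=0}=-m_{h,U}(D)\eta,\qquad m_{h,U}(k)=\frac{(U\cdot k)^2}{|k|}\coth(h|k|).
\end{equation}
The linearization of \eqref{red} is thus $(m(D)-G)\eta=0$, where
\[
m=\rho_-m_{h_-,U^-}+\rho_+m_{h_+,U^+}.
\]
This symbol is elliptic of order one exactly when \eqref{NC} holds. Gravity enters with a negative sign, as it does in an evolution problem that violates the Rayleigh--Taylor sign condition.

\subsection{The long-wave limit}

Let $\mu_1\le\mu_2$ be the eigenvalues of the matrix
\[
M=\sum_\pm\frac{\rho_\pm}{h_\pm}\,U^\pm\otimes U^\pm .
\]
Condition \eqref{NC} is equivalent to $\mu_1>0$. We choose the axes $x_1,x_2$ along the corresponding eigenvectors $e_1,e_2$ and define
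\[
\sigma=\mu_2-\mu_1,\qquad
\beta=\frac13\sum_\pm\rho_\pm h_\pm(U_1^\pm)^2,\qquad
\alpha=\frac32\left(\frac{\rho_-(U_1^-)^2}{h_-^2}-\frac{\rho_+(U_1^+)^2}{h_+^2}\right).
\]
Under \eqref{NC} we have $\beta>0$. For $G=\mu_1-\e^2$,
\begin{equation}\label{sym}
m(k)-G=\e^2+\sigma\kappa_2^2+\sum_\pm\frac{\rho_\pm}{h_\pm}(U^\pm\cdot\kappa)^2\bigl(h_\pm|k|\coth(h_\pm|k|)-1\bigr).
\end{equation}
For long waves with $\kappa$ near $\pm e_1$ this is approximately $\e^2+\sigma k_2^2/k_1^2+\beta k_1^2$, which is the symbol of the steady KP-I equation. We therefore use the variables
\begin{equation}\label{scale}
X=\left(\frac{\e x_1}{\sqrt\beta},\frac{\e^2x_2}{\sqrt{\beta\sigma}}\right),\qquad
k=\left(\frac{\e p_1}{\sqrt\beta},\frac{\e^2p_2}{\sqrt{\beta\sigma}}\right),
\end{equation}
so that $p$ is dual to $X$. The KP-I lump \cite{MZBIM} is
\[
Q(X)=\frac{4(X_2^2-X_1^2+3)}{(X_1^2+X_2^2+3)^2}.
\]
It belongs to every Sobolev space $H^s(\R^2)$ and solves $\partial_1^2(\partial_1^2Q-Q+3Q^2)-\partial_2^2Q=0$. Equivalently,
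\begin{equation}\label{KP}
Q=3K_0Q^2,\qquad K_0(p)=\bigl(1+p_1^2+p_2^2/p_1^2\bigr)^{-1},
\end{equation}
where a symbol and its Fourier multiplier are denoted by the same letter. We shall use the following result.

\begin{theorem}[Liu and Wei \cite{LW}]\label{tLW}
Every smooth solution of $\partial_1^2(\partial_1^2\xi-\xi+6Q\xi)-\partial_2^2\xi=0$ in $\R^2$ that tends to zero at infinity is a linear combination of $\partial_1Q$ and $\partial_2Q$.
\end{theorem}

\section{Main results}\label{s4}

\begin{theorem}\label{t1}
Let $\rho_\pm>0$ and $h_\pm<\infty$. Let $\mathcal K$ be a compact set of pairs $(U^+,U^-)$ satisfying the non-collinearity condition \eqref{NC} and
\begin{equation}\label{nd}
\mu_1\ne\mu_2,\qquad\alpha\ne0 .
\end{equation}
Then there is $\e_0>0$ such that, for all $(U^+,U^-)\in\mathcal K$ and $0<\e<\e_0$, problem \eqref{kin}, \eqref{dyn} with $G=\mu_1-\e^2>0$ has a non-trivial fully localized wave. Its elevation satisfies $\eta(-x)=\eta(x)$, changes sign, and has the form
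\[
\eta(x)=\frac{3\e^2}{\alpha}\,\zeta(X),\qquad\|\zeta-Q\|_{H^3(\R^2)}\to0\quad\mbox{as }\e\to0,
\]
uniformly on $\mathcal K$. The interface is real-analytic, and the velocities are real-analytic up to it. The fields $\nabla\phi^\pm$ are uniformly $O(\e^2)$ and tend to zero as $|x|\to\infty$.
\end{theorem}

\begin{theorem}\label{t2}
Let $0<h_\pm\le\infty$, $\rho_->0$, $\rho_+\ge0$ and $G\ne0$. If $U^+\times U^-=0$, or if $\rho_+=0$, then every fully localized wave is trivial.
\end{theorem}

Theorem \ref{t2} has no smallness, symmetry or sign assumption. It covers the classical water wave problem and two-layer fluids with $V^+=V^-$, for every wave velocity.

We next describe the waves of Theorem \ref{t1} for a given fluid system. Fix $\rho_->\rho_+>0$, finite depths, $g>0$ and the currents $V^\pm$, and put
\[
a_\pm=\frac{\rho_\pm}{h_\pm},\qquad a=a_++a_-,\qquad W=V^+-V^-,\qquad\gamma=\frac{a_+a_-}{a}|W|^2 .
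\]
Let $(c_\parallel,c_\perp)$ be the components of $\tilde c=c-(a_+V^++a_-V^-)/a$ along $W$ and perpendicular to it.

\begin{corollary}\label{c1}
Suppose that $\gamma>G$, and set
\[
\mathcal H(c)=\frac{ac_\perp^2}{G}-\frac{ac_\parallel^2}{\gamma-G}.
\]
With at most four exceptions, each point of the hyperbola $\mathcal H=1$ has a neighborhood in which every $c$ with $\mathcal H(c)>1$ is the velocity of a non-trivial fully localized wave.
\end{corollary}

The same equations describe a plasma supported against gravity by a magnetic field \cite{KS}. Take two perfectly conducting layers at rest, of densities $\varrho_+>\varrho_-\ge0$, where $\varrho_-=0$ corresponds to a vacuum. Let them carry curl-free and divergence-free fields $B^\pm$, tangent to $\Sigma$ and to the walls, with limits $B^\pm_\infty$ at infinity. Continuity of the total pressure is then \eqref{dyn} with $(\rho_\pm,u^\pm,G)$ replaced by $(1,B^\pm,g(\varrho_+-\varrho_-))$. Theorems \ref{t1} and \ref{t2} immediately give the following.

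\begin{corollary}\label{c2}
If $B^+_\infty$ and $B^-_\infty$ are collinear, the flat interface is the only fully localized equilibrium of this kind. If the depths are finite and $B_\infty^\pm$ satisfy \eqref{NC} and \eqref{nd}, a non-flat fully localized equilibrium exists whenever $\mu_1-g(\varrho_+-\varrho_-)$ is positive and small enough.
\end{corollary}

\begin{remark}
We make no claim of dynamical stability. Like every flat vortex sheet without surface tension, the background flow in Corollary \ref{c1} is subject to Kelvin--Helmholtz instability, and for $\gamma>G$ this instability extends to long waves. In the magnetic setting, by contrast, the inequality $m>G$ is the condition for linear stability of the flat state.
\end{remark}

\section{Estimates for the linearized problem}\label{s5}

In this section and the next, all constants and limits are uniform in $(U^+,U^-)\in\mathcal K$. Functions of $x$ are regarded as functions of $X$, and $k$, $\kappa$ as functions of $p$, through \eqref{scale}. We write $H=H^3(\R^2_X)$, which is a Banach algebra, and denote by $H_e$ its subspace of real functions with $w(-X)=w(X)$. Let $\langle p\rangle=(1+|p|^2)^{1/2}$ and
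\[
K_\e(p)=\frac{\e^2}{m(k)-G},\qquad G=\mu_1-\e^2,\quad 0<\e<1 .
\]

\begin{lemma}\label{lK}
We have $0<K_\e\le1$ and
\begin{equation}\label{Kb}
\bigl(\langle p\rangle+\e^{-1}|\kappa_2|\bigr)K_\e(p)\le C .
\end{equation}
Moreover, $\|K_\e-K_0\|_{L^\infty}\to0$ as $\e\to0$.
\end{lemma}

\begin{proof}
The first claim is clear from \eqref{sym}. The function $t\coth t-1$ is bounded below by a positive multiple of $\min(t^2,t)$. By the non-collinearity condition,
\[
\sum_\pm\frac{\rho_\pm}{h_\pm}(U^\pm\cdot\kappa)^2\ge\mu_1>0
\]
in every direction $\kappa$. Hence \eqref{sym} gives
\begin{equation}\label{low}
m(k)-G\ge C^{-1}\bigl(\e^2+\kappa_2^2+\min(|k|^2,|k|)\bigr).
\end{equation}
Considering $|k|\le1$ and $|k|>1$ separately, we see that the bracket in \eqref{low} dominates each of $\e^2$, $\e|\kappa_2|$, $\e|k|$ and $|\kappa_2||k|$. Since $\e^2|p_1|\le C\e|k|$ and $\e^2|p_2|\le C|\kappa_2||k|$, this proves \eqref{Kb}.

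We also have $\langle p\rangle K_0\le C$. It therefore suffices to prove the convergence on a fixed disc $|p|\le R$. Let $T>1$. Where $|p_2|\ge T|p_1|$, we have $K_0\le T^{-2}$ and
\[
\frac{\kappa_2^2}{\e^2}=\frac{p_2^2}{\sigma p_1^2+\e^2p_2^2}\ge\frac1{\sigma T^{-2}+\e^2},
\]
so that $K_\e\le C(T^{-2}+\e^2)$. Where $|p_2|<T|p_1|$, the term $\sigma\kappa_2^2/\e^2$ tends uniformly to $p_2^2/p_1^2$. The sum in \eqref{sym} equals
\[
\frac13\sum_\pm\rho_\pm h_\pm(U^\pm\cdot k)^2+O(|k|^4)=\e^2p_1^2+O_R(\e^3).
\]
Thus $1/K_\e-1/K_0\to0$ uniformly in this region, and so does $K_\e-K_0$. It remains to let $T\to\infty$.
\end{proof}

\begin{lemma}\label{lL}
The operator $w\mapsto QK_0w$ is compact on $H$, and $L=I-6QK_0$ is an isomorphism of $H_e$.
\end{lemma}

\begin{proof}
The multiplier $K_0$ maps $H^s$ into $H^{s+1}$. Multiplication by $Q$ is compact from $H^4$ to $H^3$, because $Q$ and its derivatives vanish at infinity. Both operators preserve real even functions, so it is enough to show that $L$ is injective on $H_e$.

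Let $Lw=0$ and $\xi=K_0w$. Then $\xi=6K_0(Q\xi)$, so $\xi$ lies in every $H^s$. In particular, it is smooth and tends to zero at infinity. Multiplying the Fourier transform of this equation by $p_1^2/K_0$, we obtain the equation of Theorem \ref{tLW}. The functions $\partial_1Q$ and $\partial_2Q$ are odd under $X\mapsto-X$, whereas $\xi$ is even. Hence $\xi=0$ and $w=6Q\xi=0$.
\end{proof}

\section{Existence under the non-collinearity condition}\label{s6}

\subsection{Expansion of the reduced equation}

We look for a solution of \eqref{red} in the form
\begin{equation}\label{ans}
\eta=\frac{3\e^2}{\alpha}K_\e w,\qquad w\in H_e\ \mbox{ close to }\ w_0:=3Q^2 .
\end{equation}
For functions on the strip we use the space $\mathcal Y=L^2\bigl(\R^2,\langle p\rangle^6dp;\,C[-h,0]\bigr)$ on the Fourier side, with the norm
\[
\|f\|_{\mathcal Y}^2=\int_{\R^2}\langle p\rangle^6\sup_z|\hat f(p,z)|^2\,dp .
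\]
The function $\sup_z|\widehat{f_1f_2}|$ is bounded by a constant times the convolution of $\sup_z|\hat f_1|$ and $\sup_z|\hat f_2|$. So $\mathcal Y$ is a Banach algebra, for the same reason as $H$. It contains $H$ as the functions independent of $z$, and the trace at $z=0$ maps $\mathcal Y$ boundedly into $H$. Elements of $\mathcal Y$ are square integrable, bounded and continuous, and they tend to zero as $|X|\to\infty$. By Lemma \ref{lP}, the operator $\mathcal P$ is bounded on $\mathcal Y^3$ uniformly in $\e$.

In this subsection $O(\e^j)$ denotes a holomorphic function of $w$ on the ball $\|w\|_H<\|w_0\|_H+2$ of the complex space $H$, with values in $H$ or $\mathcal Y$ and with norm at most $C\e^j$. Since $|k|\le C\e\langle p\rangle$, estimate \eqref{Kb} gives
\begin{equation}\label{eta}
\eta=O(\e^2),\qquad\nabla\eta=O(\e^3),\qquad\kappa_2(D)\eta=O(\e^3),
\end{equation}
where $\nabla$ is still the gradient in $x$.

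\begin{lemma}\label{lB}
For small $\e$, equation \eqref{veq} has a unique solution $v\in\mathcal Y^3$. It satisfies $v=O(\e^2)$, and
\begin{equation}\label{Bexp}
\mathcal B_{h,U}(\eta)=-m_{h,U}(D)\eta+\frac{3U_1^2}{2h^2}\,\eta^2+S_{h,U}(D)\eta^2+O(\e^5),
\end{equation}
where $S_{h,U}(k)=h^{-2}U_1\bigl((U\cdot\kappa)\kappa_1-U_1\bigr)$. The same holds with $\eta$ replaced by $-\eta$.
\end{lemma}

\begin{proof}
By \eqref{eta} we have $b=O(\e^3)$, $J^{-1}-1=O(\e^2)$ and $A-I=O(\e^2)$. In terms of \eqref{v0}, equation \eqref{veq} reads
\begin{equation}\label{v1}
v=v^0-\mathcal P\bigl[(A-I)v\bigr].
\end{equation}
The Neumann series gives a unique solution, with $v=O(\e^2)$ and $v-v^0=O(\e^4)$.

By Lemma \ref{lP}, the operator $\mathcal P$ acts on $(\eta U,0)$ through the symbol $(\kappa\cdot U)\kappa$. This symbol differs from $U_1e_1$ by at most $C|\kappa_2|$. Hence \eqref{v0} and \eqref{eta} yield
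\begin{equation}\label{v2}
v'=-\frac{U_1}{h}\,\eta\,e_1+O(\e^3),\qquad v_3=O(\e^3).
\end{equation}
Consequently,
\[
(A-I)v=\Bigl(\frac\eta hv'-bv_3,\ -b\cdot v'+\Bigl(\frac{1+b\cdot b}{J}-1\Bigr)v_3\Bigr)
=\Bigl(-\frac{U_1}{h^2}\,\eta^2e_1,\ 0\Bigr)+O(\e^5).
\]
We insert this in \eqref{v1} and use Lemma \ref{lP} and \eqref{mh}:
\[
U\cdot v'|_{z=0}=-m_{h,U}(D)\eta+\Bigl(\frac{U_1^2}{h^2}+S_{h,U}(D)\Bigr)\eta^2+O(\e^5).
\]
Finally, by \eqref{trace}, \eqref{eta} and \eqref{v2},
\[
\mathcal B_{h,U}(\eta)=\Bigl(U\cdot v'+\frac12v'\cdot v'\Bigr)\Big|_{z=0}+O(\e^6)
=U\cdot v'|_{z=0}+\frac{U_1^2}{2h^2}\,\eta^2+O(\e^5).
\]
This is \eqref{Bexp}. The argument used only \eqref{eta}, so it applies to $-\eta$ as well.
\end{proof}

By \eqref{ans}, $(m(D)-G)\eta=3\e^4w/\alpha$. We substitute \eqref{Bexp} for both layers in \eqref{red} and divide by $-3\e^4/\alpha$. The result is the equation
\begin{equation}\label{F}
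\mathcal F_\e(w):=w-3(K_\e w)^2-S_\e(K_\e w)^2-r_\e(w)=0,\qquad r_\e=O(\e).
\end{equation}
Here $S_\e=3\alpha^{-1}(\rho_-S_{h_-,U^-}-\rho_+S_{h_+,U^+})$ is a real even symbol, and
\begin{equation}\label{S}
|S_\e(p)|\le C|\kappa_2|\le C\min\bigl(1,\e|p_2/p_1|\bigr).
\end{equation}

The map $\mathcal F_\e$ preserves $H_e$. Indeed, for real even $\eta$ equation \eqref{veq} is invariant under complex conjugation and under $(v',v_3)(x,z)\mapsto(v',-v_3)(-x,z)$. By uniqueness, $v$ is real, $v'$ is even and $v_3$ is odd in $x$. Then \eqref{trace} shows that $\mathcal B_{h,U}(\pm\eta)$ is real and even.

\subsection{Solution of the reduced equation}

By Lemma \ref{lK}, $K_\e\to K_0$ in the operator norm on $H$. By \eqref{S} and dominated convergence, the uniformly bounded operators $S_\e$ tend to zero strongly. Since $K_0w_0=Q$ by \eqref{KP}, we get
\begin{equation}\label{F0}
\|\mathcal F_\e(w_0)\|_H\to0 .
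\end{equation}

Cauchy's estimates show that $Dr_\e$ and $D^2r_\e$ are bounded by $C\e$ on the ball $\|w-w_0\|_H\le1$. In particular, $D^2\mathcal F_\e$ is uniformly bounded there. Furthermore,
\[
D\mathcal F_\e(w_0)=L-2S_\e QK_0+o(1)
\]
in operator norm. As $QK_0$ is compact and $S_\e\to0$ strongly, the product $S_\e QK_0$ tends to zero in norm. Thus
\begin{equation}\label{DF}
\|D\mathcal F_\e(w)-L\|\le C\|w-w_0\|_H+o(1)\qquad\mbox{for }\|w-w_0\|_H\le1 .
\end{equation}

Using Lemma \ref{lL} and \eqref{DF}, we fix $\delta>0$ such that, for small $\e$, the map $w\mapsto w-L^{-1}\mathcal F_\e(w)$ has Lipschitz constant at most $1/2$ on the closed ball of $H_e$ with center $w_0$ and radius $\delta$. By \eqref{F0} it sends this ball into itself when $\e$ is small. Its fixed point $w$ solves \eqref{F} and satisfies
\[
\|w-w_0\|_H\le2\|L^{-1}\mathcal F_\e(w_0)\|_H\to0 .
\]
Hence $\zeta=K_\e w\to Q$ in $H^3$, and therefore uniformly. Since $Q(0,0)=4/3$ and $Q(3,0)=-1/6$, the elevation changes sign.

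By \eqref{Kb}, $\eta\in H^4(\R^2)\subset C^{2,1/2}(\R^2)$. In each layer $v$ is the gradient of a $C^1$ function and satisfies \eqref{weak}. Returning to the original variables, we obtain weak solutions $\phi^\pm\in C^1(\overline{\Omega^\pm})$ of the Neumann problems \eqref{kin}. By Schauder theory they are locally of class $C^{2,1/2}$ up to the boundary. Condition \eqref{dyn} is \eqref{red}. The integrability, size and decay of $\nabla\phi^\pm$ follow from $v=O(\e^2)$ in $\mathcal Y$.

\subsection{Analyticity}

For small $\e$ the tangent fields $u^\pm=(U^\pm,0)+O(\e^2)$ are non-collinear at every point of $\Sigma$. We flatten the boundary in the spirit of \cite{KNS} and apply the following theorem of Agmon, Douglis and Nirenberg \cite{ADN} and Morrey \cite{Mo}. Let a $C^{2,1/2}$ function solve a second-order system in a half-ball, with first-order conditions on the flat part of the boundary, all nonlinearities being analytic. If the linearization at the center is properly elliptic and satisfies the complementing condition, then the solution is analytic near the center up to the boundary.

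Choose Cartesian coordinates $(y',y_3)$ centered at a point of $\Sigma$, in which $\Sigma$ is the graph $y_3=f(y')$ with $\nabla f(0)=0$, and $\Omega^+$ lies above it. Let $\tilde f(y',t)$ be a harmonic function of class $C^{2,1/2}$ in a half-ball $t>0$, equal to $f$ at $t=0$. For large $\lambda$ the maps $(y',t)\mapsto(y',\tilde f\pm\lambda t)$ parametrize $\Omega^\pm$ locally. Let $\Phi^\pm$ be the compositions of the full potentials $U^\pm\cdot x+\phi^\pm$ with these maps. Then $(\tilde f,\Phi^+,\Phi^-)$ solves an analytic system of three second-order equations, with the three boundary conditions on $\Sigma$ taken from \eqref{kin}, \eqref{dyn}.

At the origin the normal velocities vanish, say $u^\pm=(\tau^\pm,0)$. Hence the principal part of the linearized system there is diagonal. It consists of the Laplace equation for $\dot f$ in the variables $(y',t)$ and the Laplace equations for $\dot\Phi^\pm$ in the variables $(y',y_3)$. The principal parts of the boundary conditions are
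\[
\partial_{y_3}\dot\Phi^\pm=\tau^\pm\cdot\nabla_{y'}\dot f,\qquad
\rho_-\tau^-\cdot\nabla_{y'}\dot\Phi^-=\rho_+\tau^+\cdot\nabla_{y'}\dot\Phi^+ .
\]
Consider a decaying solution with tangential frequency $\xi\ne0$, whose boundary values have amplitudes $(A_0,A_+,A_-)$. The first two conditions give $A_\pm=\mp i(\tau^\pm\cdot\xi)A_0/|\xi|$. The third then becomes
\[
\bigl(\rho_-(\tau^-\cdot\xi)^2+\rho_+(\tau^+\cdot\xi)^2\bigr)A_0=0 .
\]
Non-collinearity forces $A_0=A_\pm=0$, which is the complementing condition. This completes the proof of Theorem \ref{t1}.

\subsection{Proof of Corollary \ref{c1}}

We have $U^\pm=\pm(a_\mp/a)W-\tilde c$. Therefore $M=a\,\tilde c\otimes\tilde c+(a_+a_-/a)\,W\otimes W$, and in the basis adapted to $W$,
\[
M-GI_2=\begin{pmatrix}ac_\parallel^2+\gamma-G&ac_\parallel c_\perp\\ ac_\parallel c_\perp&ac_\perp^2-G\end{pmatrix},\qquad
\det(M-GI_2)=G(\gamma-G)\bigl(\mathcal H(c)-1\bigr).
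\]
The upper left entry is positive. So $\mu_1>G$ where $\mathcal H>1$, and $0<\mu_1=G<\mu_2$ on the hyperbola. In particular, \eqref{NC} and the first condition in \eqref{nd} hold on the hyperbola.

There, the first row of $(M-GI_2)e_1=0$ gives
\[
W\cdot e_1=-a\,t\,(\tilde c\cdot e_1),\qquad t:=\frac{|W|c_\parallel}{\gamma-G}.
\]
We have $\tilde c\cdot e_1\neq0$, since otherwise $Me_1=0$. It follows that $U_1^\pm=-(\tilde c\cdot e_1)(1\pm a_\mp t)$. Thus $\alpha=0$ exactly when
\[
\rho_-h_-^{-2}(1-a_+t)^2=\rho_+h_+^{-2}(1+a_-t)^2 .
\]
The two sides vanish at different values of $t$, so this equation has at most two roots. They correspond to at most four points of the hyperbola. Near any other point we apply Theorem \ref{t1} with $\e^2=\mu_1-G$. \qed

\section{Non-existence for failure of the non-collinearity condition}\label{s7}

We now allow $0<h_\pm\le\infty$ and $\rho_+\ge0$. If $\rho_+=0$, all terms referring to the upper layer are omitted. Theorem \ref{t2} will follow from two identities.

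\begin{proposition}\label{pV}
For every fully localized wave there are vectors $I^\pm\in\R^2$ such that
\begin{gather}
\sum_\pm\rho_\pm\,I^\pm\otimes U^\pm=-\sum_\pm\rho_\pm\int_{\Omega^\pm}\Bigl(\nabla_x\phi^\pm\otimes\nabla_x\phi^\pm+\frac12(\partial_z\phi^\pm)^2I_2\Bigr),\label{vir1}\\
G\int_{\R^2}\eta^2\,dx=\sum_\pm\rho_\pm\int_{\Omega^\pm}|\nabla_x\phi^\pm|^2 .\label{vir2}
\end{gather}
\end{proposition}

\begin{proof}
Some care is needed, because terms linear in $\nabla\phi^\pm$ are not assumed to be integrable.

\emph{Step 1: the vectors $I^\pm$.}
Fix in each layer a horizontal strip of finite positive thickness. Let $\bar\phi^\pm(x)$ be the vertical average of $\phi^\pm$ over this strip, and let $\phi^\pm_\Sigma(x)=\phi^\pm(x,\eta(x))$. Then $\nabla\bar\phi^\pm\in L^2(\R^2)$. Since $\eta$ is bounded, integration of $\partial_z\phi^\pm$ along vertical segments gives $\phi^\pm_\Sigma-\bar\phi^\pm\in L^2(\R^2)$. Likewise, $\phi^\pm-\bar\phi^\pm$ is square integrable on every part of $\Omega^\pm$ of bounded height. As $\eta\in H^1$, the fields
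\[
F^\pm=\mp\bigl(\eta\nabla\bar\phi^\pm+(\bar\phi^\pm-\phi^\pm_\Sigma)\nabla\eta\bigr)
\]
belong to $L^1(\R^2)$. We set $I^\pm=\int F^\pm dx$ and $E^\pm=\int_{\Omega^\pm}|\nabla\phi^\pm|^2$.

Let $\chi$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\chi_R=\chi(|x|/R)\chi(|z|/R)$. We take $R$ so large that the second factor equals $1$ on a horizontal slab containing $\Sigma$, the two strips and every layer of finite depth. In integrals over $\R^2$ only the first factor is kept.

\emph{Step 2: the energy identity.} We claim that
\begin{equation}\label{en}
U^\pm\cdot I^\pm=-E^\pm .
\end{equation}
We treat the lower layer and drop the index; the upper one is handled by reflection. There are constants $c_R$ such that, as $R\to\infty$,
\begin{equation}\label{cR}
\|(\phi-c_R)\nabla\chi_R\|_{L^2(\Omega)}+\|(\bar\phi-c_R)\nabla\chi_R\|_{L^2(\R^2)}\to0 .
\end{equation}
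For finite depth, let $c_R$ be the mean of $\bar\phi$ over the annulus $R<|x|<2R$. Then \eqref{cR} follows from Poincar\'e's inequality on the annulus and from $\phi-\bar\phi\in L^2(\Omega)$.

For infinite depth, apply Hardy's inequality in the three-dimensional half-space below the top of the strip. It gives a constant $c_\infty$ such that $(\phi-c_\infty)/(1+|x|+|z|)$ is square integrable there. Hence $(\bar\phi-c_\infty)/(1+|x|)\in L^2(\R^2)$, and by Step 1 the first function is square integrable on all of $\Omega$. So \eqref{cR} holds with $c_R=c_\infty$.

By \eqref{kin}, $\int_\Omega u\cdot\nabla\bigl(\chi_R(\phi-c_R)\bigr)=0$. In view of \eqref{cR}, the contribution of $\nabla\phi$ to this integral tends to $E$. The contribution of $(U,0)$ equals, by the divergence theorem and an integration by parts in $x$,
\[
-\int_{\R^2}\chi_R(\phi_\Sigma-c_R)\,U\cdot\nabla\eta
=\int_{\R^2}\chi_R\,U\cdot F+\int_{\R^2}\eta\,(\bar\phi-c_R)\,U\cdot\nabla\chi_R .
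\]
This tends to $U\cdot I$, which proves \eqref{en}.

\emph{Step 3: the balance of horizontal momentum.} Put
\[
P^+=-\frac{\rho_+}{2}\bigl(|u^+|^2-|U^+|^2\bigr),\qquad
P^-=-\frac{\rho_-}{2}\bigl(|u^-|^2-|U^-|^2\bigr)-Gz .
\]
For $i=1,2$ the field $\rho_\pm\partial_i\phi^\pm\,u^\pm+P^\pm e_i$ is divergence-free in $\Omega^\pm$ and continuous up to the boundary. Its normal component vanishes on the walls. By \eqref{kin} and \eqref{dyn} it is also continuous across $\Sigma$, and it vanishes there if $\rho_+=0$. Therefore every smooth, compactly supported, horizontal field $Z=(Z_1,Z_2,0)$ satisfies
\begin{equation}\label{mom}
\sum_\pm\int_{\Omega^\pm}\Bigl(\rho_\pm\sum_{i=1}^2\partial_i\phi^\pm\;u^\pm\cdot\nabla Z_i+P^\pm\dv Z\Bigr)=0 .
\end{equation}
We take $Z=\chi_R\,(\Lambda x,0)$, where $\Lambda$ is a constant $2\times2$ matrix. The gradient of $Z$ is bounded uniformly in $R$ and is constant on the set where $|x|,|z|<R$. The integrand in \eqref{mom} consists of three kinds of terms.

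The terms quadratic in $\nabla\phi^\pm$ converge, by dominated convergence, to
\[
\Lambda:\mathcal C-\frac12\tr\Lambda\sum_\pm\rho_\pm E^\pm,\qquad
\mathcal C:=\sum_\pm\rho_\pm\int_{\Omega^\pm}\nabla_x\phi^\pm\otimes\nabla_x\phi^\pm .
\]

In the term $-Gz\dv Z$ we first integrate in $z$. This gives $-\frac G2\eta^2$ plus a constant, multiplied by $\dv(\chi(|x|/R)\Lambda x)$. The constant contributes nothing to the integral in $x$. The limit is $-\frac G2\tr\Lambda\int\eta^2$.

The terms linear in $\nabla\phi^\pm$ are $\rho_\pm\int_{\Omega^\pm}Y^\pm\cdot\nabla\phi^\pm$, where
\[
Y^\pm=(U^\pm\cdot\nabla_x)Z-(U^\pm,0)\dv Z .
\]
These fields are horizontal, compactly supported and divergence-free, and they do not depend on $z$ near $\Sigma$. Hence
\[
\int_{\Omega^\pm}Y^\pm\cdot\nabla\phi^\pm=\pm\int_{\R^2}\phi^\pm_\Sigma\,Y^\pm\cdot\nabla\eta=\int_{\R^2}Y^\pm\cdot F^\pm .
\]
Since $F^\pm\in L^1$ and $Y^\pm$ is uniformly bounded, this converges to $(\Lambda U^\pm-U^\pm\tr\Lambda)\cdot I^\pm$. By \eqref{en}, the limit equals $\Lambda U^\pm\cdot I^\pm+E^\pm\tr\Lambda$.

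We add the three limits and use that $\Lambda$ is arbitrary:
\begin{equation}\label{ten}
\sum_\pm\rho_\pm I^\pm\otimes U^\pm+\mathcal C+\ell\,I_2=0,\qquad
\ell:=\frac12\sum_\pm\rho_\pm E^\pm-\frac G2\int_{\R^2}\eta^2 .
\end{equation}
The trace of \eqref{ten}, together with \eqref{en}, gives
\[
2\ell=\sum_\pm\rho_\pm\int_{\Omega^\pm}(\partial_z\phi^\pm)^2 .
\]
Inserting this in the two relations \eqref{ten}, we obtain \eqref{vir1} and \eqref{vir2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Under either hypothesis there is a unit vector $e\in\R^2$ with $\rho_\pm U^\pm\cdot e=0$. The left-hand side of \eqref{vir1} annihilates $e$. Therefore
\[
\sum_\pm\rho_\pm\int_{\Omega^\pm}\Bigl((e\cdot\nabla_x\phi^\pm)^2+\frac12(\partial_z\phi^\pm)^2\Bigr)=0 .
\]
In the strips of Step 1 the gradients $\nabla\phi^\pm$ are thus invariant under translations along $e$. Being square integrable, they vanish there. Since $\phi^\pm$ are harmonic, the gradients vanish throughout the layers. Now \eqref{vir2} and $G\ne0$ give $\eta=0$.
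\end{proof}

\section{Open problems}\label{s8}

Theorems \ref{t1} and \ref{t2} show that non-collinearity is necessary for fully localized gravity waves and that, under \eqref{nd}, it is sufficient for $G$ slightly below $\mu_1$. They do not determine all values of $G$ for which such waves exist. For $G>\mu_1$ the symbol $m-G$ has real zeros, and we expect radiation to prevent localization, but we have no proof. The cases $\alpha=0$ and $\mu_1=\mu_2$ have different long-wave limits and are not treated here. Theorem \ref{t2} does not address overhanging interfaces or waves of infinite energy.

It would also be interesting to continue the waves of Theorem \ref{t1} to large amplitude. The problem stays elliptic as long as $u^+\times u^-\ne0$ on $\Sigma$. The appearance of a point where the two velocities become collinear is therefore a natural candidate for the end of the branch.

\end{document}
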